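\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\UT}{\mathrm{UT}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}[1]{\overline{#1}}

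\begin{document}

\title[Classes of weight zero and Massey products]{Classes of weight zero and
applications to Massey products over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{12G05, 55S30, 14F20}

\begin{abstract}
We give an obstruction to the existence of fourfold Massey products in mod $p$
Galois cohomology, carried by classes of weight zero along a normal crossings
divisor. Our first application is to function fields. For every function field of
transcendence degree at least two, and every prime $p$ other than the
characteristic, strong Massey vanishing fails and the Galois cochain algebra is not
formal. This includes $\CC(x,y)$, and answers the questions of Hopkins--Wickelgren
and Min\'a\v{c}--T\^an for all function fields over algebraically closed fields.
Our second application is to curves over $k((t))$ with $k$ algebraically closed.
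There the obstruction is the only one: strong Massey vanishing holds if and only if
the dual graph of the reduction is a tree.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a field and $p$ a prime different from its characteristic. The
continuous cochains of the absolute Galois group of $F$, with coefficients in
$\FF_p$, form a dg-algebra $C^*(F)$. When $F$ contains the $p$-th roots of unity,
its cohomology ring $H^*(F)$ is described by the norm residue theorem. Hopkins and
Wickelgren \cite{HoWi} asked whether $C^*(F)$ is formal, so that the cochains would
carry no further multiplicative information. A concrete consequence of formality is
the \textit{strong Massey vanishing} property, proposed by Min\'a\v{c} and T\^an
\cite[Question 4.2]{MT2}: if $\chi_1,\dots,\chi_n\in H^1(F)$ and all the products
$\chi_i\cup\chi_{i+1}$ are zero, then the Massey product
$\langle\chi_1,\dots,\chi_n\rangle$ contains zero.

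This property holds over every field when $n=3$, by work of Matzri, Efrat--Matzri
and Min\'a\v{c}--T\^an (see \cite{EM}, \cite{MT1}). It holds for all $n$ over
fields of virtual cohomological dimension at most one \cite{PS}, and over number
fields without a primitive $p$-th root of unity \cite{MMRT}. The first negative
results were arithmetic. Positselski \cite{Po} showed that certain local fields are
not formal, and Harpaz and Wittenberg found a fourfold product over $\QQ$, at
$p=2$, which is not defined although the consecutive cup products vanish
\cite[Example A.15]{GMT}. We refer to P\'al and Quick \cite{PQ2} for recent results
on number fields. Positselski asked whether formality can also fail for a field with
an algebraically closed subfield. Merkurjev and Scavia \cite{MS1}, \cite{MS2} showed
that it can: the product $\langle 1-x,x,y,1-y\rangle$ is not defined over the
function field of the Severi--Brauer variety of the cyclic algebra $(x,y)$ over
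$k(x,y)$. This field depends on $p$ and has transcendence degree $p+1$ over $k$. To
our knowledge, both questions have remained open for the function fields of complex
surfaces, beginning with $\CC(x,y)$.

In this paper, we settle them for every function field of dimension at least two.
Our setting resembles that of Chataur and Cirici \cite{ChCi}, who construct the
weight filtration on cochains, with arbitrary coefficients and compatibly with the
multiplicative structure, by working with sheaves along normal crossings divisors.
Higher operations can then be examined on the graded pieces. These are given by
residues at one end of the filtration and by the cohomology of a dual complex at the
other. We work with a cycle of curves on a regular surface. Take a
class $b$ of weight zero along the cycle, and classes $a$, $c$, $d$ which are
ramified along alternate curves. We show that the residues of a defining system for
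$\langle a,b,c,d\rangle$ provide a primitive for the cocycle that $b$ induces on the
dual graph. Hence the Massey product is not defined if this cocycle is essential
(Theorem \ref{obstruction}). On the other hand, a class of weight zero splits along
each curve, and this allows one to choose $a$ and $c$ among its norms, so that the
cup products vanish (Theorem \ref{realization}).

The only compatibility between products and weights that the proofs require is the
classical formula for the residue of a cup product, so they do not depend on the
operadic results of \cite{ChCi}. Cycles of curves were used by Colliot-Th\'el\`ene,
Parimala and Suresh \cite{CPS} to obstruct local-global principles, and the covers
defined by our classes of weight zero are a semi-local version of the split covers
of Harbater, Hartmann and Krashen \cite{HHK}.

\medskip
\textbf{Function fields}.
The simplest instance is completely explicit. If $k$ contains a primitive $p$-th
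root of unity, then over $k(x,y)$ the Massey product
\[\langle\, 1-x,\ x,\ y^p-x,\ x-y^p\,\rangle\]
is not defined, although the three consecutive cup products vanish (Example
\ref{explicit}). More generally, we produce such a fourfold product over every
finitely generated extension of transcendence degree at least two of an arbitrary
field, and over every finitely generated transcendental extension of $\QQ$, with no
assumption on roots of unity (Theorem \ref{mainfunction}). The cochain algebra of
such a field admits no minimal model with $m_3=0$. It follows that a function field
over an algebraically closed field is formal, or satisfies strong Massey vanishing,
exactly when its transcendence degree is at most one (Corollary \ref{algclosed}).
Thus both the length of the product and the dimension of the field are as small as
possible. Our products are not defined, so they say nothing about the weaker Massey
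vanishing conjecture, which concerns defined products.

\medskip
\textbf{Curves over Laurent series fields}.
Let $F$ be the function field of a curve over $k((t))$, with $k$ algebraically
closed. The weight zero part of the first cohomology of the special fibre of a
normal crossings model is the cohomology of its dual graph. We prove that $F$
satisfies strong Massey vanishing, for products of all lengths, if and only if this
group is zero (Theorem \ref{maincurves}). For instance, the property holds for
$\CC((t))(x)$ and fails for the function field of a Tate curve.

\medskip
Section \ref{SecMassey} collects the facts on Massey products and proves a lemma on
residues at a normal crossing. The obstruction is constructed in Section
\ref{SecPolygons}. Sections \ref{SecFunction} and \ref{SecCurves} contain the two
applications, and neither proof depends on the other.

\section{Massey products and residues}\label{SecMassey}
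In this section we extract two equations in degree two from a defining system of a
fourfold Massey product. We then compare their residues along the two branches of a
normal crossing.

\subsection{Preliminaries on Massey products}
We fix a prime $p$. All fields have characteristic different from $p$, and all
homomorphisms of profinite groups are continuous. We write $G_F$ for the absolute
Galois group of $F$ and $C^*(F)$ for its algebra of continuous inhomogeneous
cochains with values in $\FF_p$. Thus $H^1(F)=\mathrm{Hom}(G_F,\FF_p)$.

\begin{definition}
Let $n\geq 3$. A \textit{defining system} for $\chi_1,\dots,\chi_n\in H^1(F)$ is a
family of cochains $a_{ij}\in C^1(F)$, for $1\leq i<j\leq n+1$ and
$(i,j)\neq(1,n+1)$, such that $a_{i,i+1}=\chi_i$ and
\begin{equation}\label{defsys}
a_{ij}(gh)=a_{ij}(g)+a_{ij}(h)+\sum_{i<l<j}a_{il}(g)\,a_{lj}(h)
\quad\text{for all }g,h\in G_F.
\end{equation}
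The Massey product $\langle\chi_1,\dots,\chi_n\rangle$ is \textit{defined} if a
defining system exists. It \textit{vanishes} if some defining system can be
completed by a cochain $a_{1,n+1}$ satisfying (\ref{defsys}).
\end{definition}

Equation (\ref{defsys}) says that $da_{ij}=-\sum_l a_{il}\cup a_{lj}$. It is also
the rule for multiplying matrices. So, as observed by Dwyer \cite{Dw}, the product
vanishes if and only if $(\chi_1,\dots,\chi_n)$ is the superdiagonal of a
homomorphism from $G_F$ to the group $\UT_{n+1}$ of upper unitriangular matrices
over $\FF_p$.

\begin{definition}
The field $F$ satisfies \textit{strong Massey vanishing} if
$\langle\chi_1,\dots,\chi_n\rangle$ vanishes whenever $n\geq3$ and
$\chi_i\cup\chi_{i+1}=0$ for all $i$. An \textit{obstructed quadruple} over $F$ is
a sequence $a,b,c,d\in H^1(F)$ with
\[a\cup b=b\cup c=c\cup d=0\]
such that $\langle a,b,c,d\rangle$ is not defined.
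\end{definition}

A dg-algebra is \textit{$A_3$-formal} if it has a minimal $A_\infty$-model with
$m_3=0$. Formal dg-algebras are $A_3$-formal. The next lemma is known (see
\cite{MS2} and \cite[Proposition 2.14]{PQ1}).

\begin{lemma}\label{formality}
If there is an obstructed quadruple over $F$, then $F$ does not satisfy strong
Massey vanishing and $C^*(F)$ is not $A_3$-formal.
\end{lemma}
\begin{proof}
The first claim is clear. Let $f$ be an $A_\infty$-quasi-isomorphism to $C^*(F)$
from a minimal model with $m_3=0$, and let $\chi_1,\dots,\chi_4$ have vanishing
consecutive products. For $1\leq j-i\leq3$, evaluate the $A_\infty$-relation for $f$
on $(\chi_i,\dots,\chi_{j-1})$. The terms involving the operations $m_2$ and $m_3$
of the model are zero. What remains says that the cochains
$f_{j-i}(\chi_i,\dots,\chi_{j-1})$, with suitable signs, form a defining system.
\end{proof}

Suppose that $F$ contains a primitive $p$-th root of unity $\zeta$. We use $\zeta$
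to identify $H^1(F)$ with $F^\times/F^{\times p}$, and write $(f,g)\in H^2(F)$ for
the cup product of the classes of $f,g\in F^\times$. Recall that $(f,g)=0$ if and
only if $g$ is a norm from $F(f^{1/p})$. In particular $(f,1-f)=(f,-f)=0$.

\subsection{Restriction to a cyclic extension}
\begin{lemma}\label{cyclic}
Assume $\zeta\in F$. Let $a,b,c,d\in F^\times$, where $b$ is not a $p$-th power, and
let $L=F(b^{1/p})$. If $\langle a,b,c,d\rangle$ is defined, then there are
$e,e'\in L^\times$ and $\tau\in\Gal(L/F)$ such that
\begin{equation}\label{twoeq}
(a,e)+(e',c)=0\quad\text{and}\quad (e,d)=0\quad\text{in }H^2(L),
\end{equation}
and $\tau(e)\equiv ec$ modulo $L^{\times p}$.
\end{lemma}
\begin{proof}
Let $(a_{ij})$ be a defining system. The character $b=a_{23}$ is zero on $G_L$. By
(\ref{defsys}), the restrictions $e$ of $a_{24}$ and $e'$ of $a_{13}$ to $G_L$ are
characters. The restrictions to $G_L$ of the equations
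\[da_{14}=-a\cup a_{24}-a_{13}\cup c\quad\text{and}\quad
da_{25}=-b\cup a_{35}-a_{24}\cup d\]
give (\ref{twoeq}). Choose $\sigma\in G_F$ with $b(\sigma)=1$. For $g\in G_L$ put
$g'=\sigma g\sigma^{-1}$. Then
\[a_{24}(\sigma)+e(g)+c(g)=a_{24}(\sigma g)=a_{24}(g'\sigma)=e(g')+a_{24}(\sigma).\]
So the character $g\mapsto e(\sigma g\sigma^{-1})$ is $e+c$. This character is the
Kummer class of $\sigma^{-1}(e)$, and we take $\tau=\sigma^{-1}|_L$.
\end{proof}

\subsection{Residues at a normal crossing}
Let $B$ be a regular local ring of dimension two containing $1/p$ and $\zeta$, with
fraction field $L$. A prime element $q\in B$ defines a valuation $v_q$, with residue
field $\kappa(q)$, and a residue homomorphism
\[\partial_q:H^2(L)\lra\kappa(q)^\times/\kappa(q)^{\times p},\qquad
\partial_q(f,g)=(-1)^{v_q(f)v_q(g)}\,\ov{f^{\,v_q(g)}g^{-v_q(f)}}\]
(see \cite[Chapter 7]{GS}). For $f\in B$ prime to $q$, denote by $[q,f]$ the length
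of $B/(q,f)$. This number is symmetric in $q$ and $f$ when both are prime. The
assignment $\ov f\mapsto[q,f]$ extends to a homomorphism
$\ord_q:\kappa(q)^\times\to\ZZ$ (see \cite[Appendix A.3]{Fu}). We obtain
homomorphisms
\[r_q:=\ord_q\circ\,\partial_q:H^2(L)\lra\FF_p.\]

\begin{lemma}\label{node}
Let $a,c$ be a regular system of parameters of $B$, and let $d$ be a unit multiple
of $c$. If $e,e'\in L^\times$ satisfy (\ref{twoeq}), then
\[v_c(e)+v_a(e')\equiv0\pmod p.\]
\end{lemma}
\begin{proof}
Since $B$ is factorial, we may write
\[e=u\,a^m c^\lambda\prod_k q_k^{n_k},\]
where $u$ is a unit and $a$, $c$ and the $q_k$ are pairwise non-associate primes.
All congruences below are modulo $p$. Applying $r_{q_k}$ to the two equations
(\ref{twoeq}) gives
\[n_k[q_k,a]\equiv v_{q_k}(e')\,[q_k,c]\quad\text{and}\quad n_k[q_k,c]\equiv0.\]
If $n_k\not\equiv0$, the second congruence gives $[q_k,c]\equiv0$, and then the
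first gives $[q_k,a]\equiv0$. So in every case $n_k[q_k,a]\equiv0$. Since
$[a,c]=1$, it follows that
\[r_a(a,e)=-\lambda-\sum_k n_k[a,q_k]\equiv-\lambda
\quad\text{and}\quad r_a(e',c)=-v_a(e').\]
The sum of these two residues is zero by the first equation in (\ref{twoeq}).
\end{proof}

\begin{remark}
The entries of a defining system may be ramified along arbitrary curves $q_k$
through the closed point. The lemma says that the two equations together force these
curves to contribute multiples of $p$ to the intersection numbers. One equation
alone does not, in accordance with the vanishing of triple Massey products.
\end{remark}

\section{Polygons}\label{SecPolygons}
In this section we attach a period to each class of weight zero along a cycle of
curves, and show that it obstructs fourfold Massey products. We then prove that
every such cycle gives rise to an obstructed quadruple.

\subsection{Classes of weight zero}
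Let $S$ be a regular Noetherian domain containing $1/p$ and $\zeta$.

\begin{definition}
A \textit{polygon} $Z$ in $S$ consists of distinct primes $\qq_i$ of height one,
called \textit{sides}, and distinct primes $\mm_i$ of height two, called
\textit{corners}, indexed by $i\in\ZZ/2r$ for some $r\geq1$, such that:
\begin{enumerate}[(i)]
\item the sides contained in $\mm_i$ are exactly $\qq_i$ and $\qq_{i+1}$, and
\item the ideal $\qq_i+\qq_{i+1}$ generates the maximal ideal of $S_{\mm_i}$.
\end{enumerate}
We denote by $S_Z$ the semi-localization of $S$ at the corners, and by $I$ and $J$
the products of the even and of the odd sides, respectively.
\end{definition}

The case $r=1$ is that of two curves which cross twice. The \textit{dual graph}
$\Gamma$ of $Z$ has a vertex for each side and an edge for each corner. It is a
circle, so $H^1(\Gamma,\FF_p)=\FF_p$.

\begin{definition}
A unit $b\in S_Z^\times$ has \textit{weight zero} along $Z$ if its image in each
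$S_Z/\qq_i$ is a $p$-th power $b_i^p$. In this case $b_{i+1}=\zeta^{n_i}b_i$ in the
residue field of $\mm_i$, for a unique $n_i\in\FF_p$. The \textit{period} of $b$ is
\[[b]:=\sum_i n_i\in\FF_p=H^1(\Gamma,\FF_p).\]
\end{definition}

Changing a root $b_i$ changes $n_{i-1}$ and $n_i$ by opposite amounts, so the period
is well defined. If $b$ is a $p$-th power in the fraction field, then it is one in
$S_Z$ and $[b]=0$. The terminology comes from the weight spectral sequence of a
normal crossings curve, in which the classes of weight zero are those that vanish on
each component, and form the cohomology of the dual graph.

\subsection{The obstruction}
\begin{theorem}\label{obstruction}
Let $Z$ be a polygon in $S$ and let $F$ be the fraction field of $S$. Suppose that
$a$ generates $IS_Z$, that $c$ and $d$ both generate $JS_Z$, and that $b$ has weight
zero along $Z$. If $\langle a,b,c,d\rangle$ is defined over $F$, then $[b]=0$.
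\end{theorem}
\begin{proof}
Assume that the product is defined and that $[b]\neq0$. Then $L=F(b^{1/p})$ has
degree $p$ over $F$, and it is the fraction field of the finite \'etale
$S_Z$-algebra
\[B=S_Z[z]/(z^p-b).\]
The primes of $B$ over $\qq_i$ are the ideals $\qq_{i,j}=(\qq_i,\,z-\zeta^jb_i)$,
for $j\in\FF_p$. There are $p$ maximal ideals over $\mm_i$, and they join
$\qq_{i+1,j}$ to $\qq_{i,j+n_i}$. So these primes are the vertices and edges of a
cyclic covering $\wt\Gamma\to\Gamma$ of degree $p$, with monodromy $\pm[b]$. In
particular $\wt\Gamma$ is connected.

Take $e$, $e'$ and $\tau$ as in Lemma \ref{cyclic}. Define a function $\lambda$ on
the vertices of $\wt\Gamma$, with values in $\FF_p$, by
\[\lambda(\qq)=\begin{cases}
v_\qq(e)&\text{if $\qq$ lies over an odd side,}\\
-v_\qq(e')&\text{if $\qq$ lies over an even side.}
\end{cases}\]
Since $B$ is \'etale over $S_Z$, the pair $a,c$ is a regular system of parameters at
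every maximal ideal of $B$. By Lemma \ref{node}, the function $\lambda$ takes the
same value at the two ends of every edge. Hence it is constant. But if $\qq$ lies
over an odd side, then
\[\lambda(\tau^{-1}\qq)=v_\qq(\tau e)=v_\qq(e)+v_\qq(c)=\lambda(\qq)+1,\]
which is a contradiction.
\end{proof}

\begin{example}\label{explicit}
Let $k$ be a field containing $\zeta$, let $S=k[x,y]$, and put
\[a=1-x,\qquad b=x,\qquad c=y^p-x,\qquad d=x-y^p.\]
The curves $a=0$ and $c=0$ cross transversally at $(1,1)$ and at $(1,\zeta)$, so
they form a polygon with these two corners. The function $b$ has the $p$-th root $1$
on the first curve and the $p$-th root $y$ on the second. The two roots agree at
$(1,1)$ and differ by $\zeta$ at $(1,\zeta)$. Thus $b$ has weight zero and
$[b]\neq0$. We have $(a,b)=0$ and $(c,d)=0$. Also $(b,c)=0$, since $c$ is the norm
of $y-x^{1/p}$. By Theorem \ref{obstruction}, the sequence $a,b,c,d$ is an
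obstructed quadruple over $k(x,y)$.
\end{example}

\subsection{Construction of obstructed quadruples}
Now let $F$ be any field. Put $F'=F(\zeta)$ and $\Delta=\Gal(F'/F)$, and let
$\omega:\Delta\to\FF_p^\times$ be the cyclotomic character. The order of $\Delta$ is
prime to $p$. Hence restriction $H^*(F)\to H^*(F')$ is injective, and it identifies
$H^1(F)$ with the group of classes $f\in F'^\times/F'^{\times p}$ satisfying
$\delta(f)\equiv f^{\omega(\delta)}$ for all $\delta\in\Delta$. Choose positive
integers $m_\delta$ with $m_\delta\,\omega(\delta)=1$ in $\FF_p$ and $m_1=1$. Then
for every $f\in F'^\times$, the class of
\[T(f):=\prod_{\delta\in\Delta}\delta(f)^{m_\delta}\]
lies in $H^1(F)$.

\begin{definition}
Let $S$ be a $\Delta$-stable regular Noetherian domain with fraction field $F'$,
containing $1/p$. A polygon $Z$ in $S$ is \textit{free} if, for $\delta\neq1$, no
corner of $Z$ contains a side of $\delta Z$.
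\end{definition}

Such a ring $S$ contains $\zeta$, since it is normal. When $\zeta\in F$, every
polygon is free.

\begin{theorem}\label{realization}
If $S$ contains a free polygon, then there is an obstructed quadruple over $F$.
\end{theorem}
\begin{proof}
Let $Z$ be a free polygon and let $R$ be the semi-localization of $S$ at the corners
of all the translates $\delta Z$. It is $\Delta$-stable, and it is factorial because
it is regular and semi-local. We regard $I$ and $J$ as ideals of $R$. Let $N$ be the
product of the sides of the translates $\delta Z$ with $\delta\neq1$. By freeness
$N+IJ=R$, and $I+J$ is the intersection of the corners of $Z$.

We first construct $b$. Choose $w\in R$ with $w\equiv\zeta$ modulo $\mm_0$ and
$w\equiv1$ modulo the other corners of $Z$. Then $w^p\equiv1$ modulo $I+J$. So there
is $b'\in R$ with
\[b'\equiv1\pmod I,\qquad b'\equiv w^p\pmod J,\qquad b'\equiv1\pmod N.\]
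It is a unit, being congruent to $1$ modulo each maximal ideal. Put $b=T(b')$. For
$\delta\neq1$ we have $\delta(N)\subset IJ$, and therefore $b\equiv b'$ modulo $IJ$.
Thus $b$ has the $p$-th root $1$ on the even sides and the $p$-th root $w$ on the
odd sides. It has weight zero along $Z$, and $[b]=1$.

We next construct $a$ and $c$. The ring $B=R[z]/(z^p-b)$ is a regular semi-local
domain with fraction field $L=F'(b^{1/p})$, so it is factorial. Each side of $Z$
splits completely in $B$. Choose one prime of $B$ over each even side, and let
$\alpha$ generate the product of these primes. The product of the conjugates of
$\alpha$ under $\Gal(L/F')$ generates $IB$. Hence $a'=N_{L/F'}(\alpha)$ generates
$I$. In the same way we find a norm $c'$ from $L$ which generates $J$. Put
\[a=T(a'),\qquad c=T(c'),\qquad d=-c.\]
For $\delta\neq1$, the elements $\delta(a')$ and $\delta(c')$ are units in $S_Z$. So
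$a$ generates $IS_Z$, while $c$ and $d$ generate $JS_Z$. By Theorem
\ref{obstruction}, the product $\langle a,b,c,d\rangle$ is not defined over $F'$.

The element $\delta(a')$ is a norm from $F'(\delta(b)^{1/p})$. This field is $L$,
since $\delta(b)\equiv b^{\omega(\delta)}$. Hence $a$ is a norm from $L$, and so is
$c$. We get
\[(a,b)=(b,c)=(c,d)=0\quad\text{in }H^2(F').\]
Finally, the classes of $a$, $b$ and $c$ lie in $H^1(F)$. So does the class of $d$,
because $-1$ is a $p$-th power when $p$ is odd, and $F'=F$ when $p=2$. The three cup
products vanish over $F$ by the injectivity of restriction, and a defining system
over $F$ would restrict to one over $F'$.
\end{proof}

\section{Function fields}\label{SecFunction}
In this section we find free polygons on models of function fields. The construction
treats surfaces over a field and arithmetic surfaces at the same time.

\subsection{Existence of polygons}
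\begin{definition}
A field $K$ has \textit{enough valuations} if, for every finite subset of
$K^\times$, there are two distinct normalized discrete valuations of $K$ for which
all its elements are units.
\end{definition}

\begin{example}\label{enough}
The fraction field of a normal Noetherian domain with infinitely many primes of
height one has enough valuations. This applies to $\QQ$, and to $k(t)$ and
$k((s,t))$ for any field $k$. The field $\QQ(\mu_{p^\infty})$ also has enough
valuations, since it is unramified at all primes other than $p$.
\end{example}

\begin{prop}\label{existence}
Let $K$ have enough valuations and let $F$ be a finite separable extension of
$K(x)$. Then there is a $\Delta$-stable regular Noetherian domain $S$ with fraction
field $F(\zeta)$, which contains $1/p$ and a free polygon.
\end{prop}
\begin{proof}
Write $F=K(x)(y)$, where $y$ has monic minimal polynomial $P\in K[x][Y]$, and let
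$D\in K[x]$ be the discriminant of $P$. Since $K$ is infinite, there is $m\in K$
such that $u=\zeta+m$ satisfies $D(u)\neq0$. Choose two discrete valuations of $K$
for which $p$, the norm of $D(u)$ from $K(\zeta)$ to $K$, and the nonzero elements
among $m$ and the coefficients of $P$ are all units. The intersection $O$ of the two
valuation rings is a principal ideal domain with two maximal ideals. Let $\pi$
generate its Jacobson radical.

The ring $O'=O[\zeta]$ is finite \'etale over $O$. So it is a Dedekind domain with
at least two maximal ideals, and $\pi$ generates its Jacobson radical. The element
$D(u)$ is a unit of $O'$, and hence so is $D(u+\pi)$. Put
\[S_0=O'[x,1/D]\quad\text{and}\quad S=S_0[y]\subset F(\zeta).\]
Both rings are finite \'etale over $O[x,1/D]$, because they are obtained from it by
adjoining roots of monic polynomials with invertible discriminant. Therefore $S$ is
regular and finite \'etale over $S_0$. It is $\Delta$-stable.

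Let $s=x-u$ and $t=x-u-\pi$. We have $S_0/(s)\cong O'\cong S_0/(t)$. Hence the
closed subschemes $V(s)$ and $V(t)$ of $\Spec S$ are finite \'etale over $\Spec O'$.
In particular, each is a disjoint union of regular irreducible curves. Each of these
curves maps onto $\Spec O'$, so it has at least two closed points. The intersection
$V(s,t)=V(s,\pi)=V(t,\pi)$ is reduced, and consists of all the closed points of
$V(s)$, which are also all the closed points of $V(t)$. At each of them, $s,t$ is a
regular system of parameters.

Consider the bipartite graph whose vertices are the components of $V(s)$ and of
$V(t)$, and whose edges are the points of $V(s,t)$. It is finite and non-empty, and
every vertex has valence at least two. So it contains a cycle, which is a polygon
$Z$ in $S$.

Let $\delta\neq1$. Then $\delta(\zeta)\neq\zeta$, so $\zeta-\delta(\zeta)$ is a unit
of $O'$. Modulo the ideal $(s,t)$, both $\delta(s)$ and $\delta(t)$ are congruent to
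this unit. Thus no corner of $Z$ contains a side of $\delta Z$.
\end{proof}

\subsection{Applications}
\begin{theorem}\label{mainfunction}
Let $F$ be a field of one of the following kinds, and let $p$ be a prime different
from its characteristic.
\begin{enumerate}[(1)]
\item A finitely generated extension of transcendence degree at least two of an
arbitrary field.
\item A finitely generated transcendental extension of a field with enough
valuations.
\end{enumerate}
Then there is an obstructed quadruple over $F$. In particular, $F$ does not satisfy
strong Massey vanishing, and $C^*(F)$ is neither formal nor $A_3$-formal.
\end{theorem}
\begin{proof}
Choose a transcendence basis and apply Example \ref{enough}. In both cases, $F$ is a
finite extension of $K(x)$ for a field $K$ with enough valuations. A purely
inseparable extension does not change the absolute Galois group, so we may assume
that $F/K(x)$ is separable. The result follows from Proposition \ref{existence},
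Theorem \ref{realization} and Lemma \ref{formality}.
\end{proof}

\begin{remark}
Appending zeros to an obstructed quadruple gives, for every $n\geq4$, a sequence of
length $n$ with vanishing consecutive cup products whose Massey product is not
defined.
\end{remark}

\subsubsection*{Function fields over algebraically closed fields}
Here the theorem gives a complete answer.

\begin{corollary}\label{algclosed}
Let $F$ be a finitely generated extension of an algebraically closed field $k$ of
characteristic different from $p$. The following are equivalent:
\begin{enumerate}[(1)]
\item $C^*(F)$ is formal.
\item $C^*(F)$ is $A_3$-formal.
\item $F$ satisfies strong Massey vanishing.
\item $F$ has transcendence degree at most one over $k$.
\end{enumerate}
\end{corollary}
\begin{proof}
If (4) fails, then (1), (2) and (3) fail by Theorem \ref{mainfunction}. If (4)
holds, then $H^i(F)=0$ for $i\geq2$ by Tsen's theorem. The equations (\ref{defsys})
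can then be solved by induction on $j-i$, which gives (3). Moreover, in a strictly
unital minimal model of $C^*(F)$, the operations $m_n$ with $n\geq3$ take values in
degrees at least two. So they vanish, which gives (1) and (2).
\end{proof}

\subsubsection*{Finitely generated fields}
A finitely generated field which is neither finite nor global is either
transcendental over $\QQ$, or of transcendence degree at least two over a finite
field. We obtain:

\begin{corollary}
Let $F$ be a finitely generated field which is neither finite nor global. Then there
is an obstructed quadruple over $F$ at every prime different from the
characteristic.
\end{corollary}

For example, $\QQ(x)$ fails strong Massey vanishing at every odd prime, whereas
$\QQ$ satisfies it at these primes by \cite{MMRT}.

\subsubsection*{Fields of power series}
Theorem \ref{realization} also applies to fields which are not finitely generated.

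\begin{example}
Let $k$ be any field, $n\geq3$ and $F=k((x_1,\dots,x_n))$. In the ring
$S=k(\zeta)[[x_1,\dots,x_n]]$ put $s=x_1-\zeta x_2$. The primes $(s)$ and
$(s-x_3(x_3-x_2))$ form a polygon with corners $(s,x_3)$ and $(s,x_3-x_2)$. For
$\delta\neq1$, the images under $\delta$ of the two generators are congruent to
$(\zeta-\delta(\zeta))x_2$ modulo either corner. So the polygon is free, and there
is an obstructed quadruple over $F$.
\end{example}

\section{Curves over Laurent series fields}\label{SecCurves}
In this section, $k$ is an algebraically closed field and $F$ is the function field
of a curve over $k((t))$. We show that classes of weight zero account for every
failure of strong Massey vanishing over $F$.

\subsection{Models and patching}
The field $F$ has a regular projective model $\Xx$ over $k[[t]]$ whose reduced
special fibre $Y$ is a strict normal crossings divisor. Any divisor on $\Xx$ can be
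made to have strict normal crossings by blowing up closed points, and any two such
models are related by these blow-ups (see \cite[Chapters 8 and 9]{Liu}). Let
$\Gamma$ be the dual graph of $Y$, which is connected. A blow-up either subdivides
an edge of $\Gamma$ or attaches a leaf, so the homotopy type of $\Gamma$ depends
only on $F$.

We recall the patching theorem of Harbater, Hartmann and Krashen. Let $\Pp$ be a
finite set of closed points of $Y$ which contains the singular points and meets
every component. For $P\in\Pp$, let $F_P$ be the fraction field of the completed
local ring $\widehat R_P$ of $\Xx$ at $P$. For each component $U$ of
$Y\setminus\Pp$, let $R_U\subset F$ be the ring of functions regular at all points
of $U$, let $\widehat R_U$ be its $t$-adic completion, and let $F_U$ be the fraction
field of $\widehat R_U$. If $P$ lies in the closure of $U$, then $U$ defines a
\textit{branch} $\wp$ at $P$, which is a prime of height one of $\widehat R_P$. The
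completion $F_\wp$ of $F_P$ at $\wp$ contains $F_U$.

\begin{theorem}[\cite{HHK}, Sections 2 and 3]\label{patching}
Let $G$ be a finite group. Base change is an equivalence from the category of
$G$-torsors over $F$ to the category of families of $G$-torsors over the fields
$F_P$ and $F_U$, together with isomorphisms between them over the fields $F_\wp$.
\end{theorem}

We use two consequences. First, homomorphisms $G_{F_P}\to G$ and $G_{F_U}\to G$
which agree up to conjugation on each $G_{F_\wp}$ are conjugate to the restrictions
of a single homomorphism $G_F\to G$. Second, the characters in $H^1(F)$ which vanish
over all $F_P$ and $F_U$ are classified by the first cohomology of the graph whose
vertices are the $P$ and the $U$ and whose edges are the branches. This graph is
homotopy equivalent to $\Gamma$. So if $\Gamma$ is a tree, all such characters are
zero.

\subsection{The criterion}
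For $x\in\FF_p^n$, denote by $u(x)\in\UT_{n+1}$ the matrix with superdiagonal $x$
and zeros above it. Direct multiplication shows that
\begin{equation}\label{commute}
u(x)u(y)=u(y)u(x)\iff x_iy_{i+1}=x_{i+1}y_i\ \text{ for all }i.
\end{equation}
These matrices also give strong Massey vanishing for right-angled Artin pro-$p$
groups (see \cite{BCQ}).

\begin{theorem}\label{maincurves}
The following are equivalent:
\begin{enumerate}[(1)]
\item $F$ satisfies strong Massey vanishing.
\item There is no obstructed quadruple over $F$.
\item $\Gamma$ is a tree, that is, $H^1(\Gamma,\FF_p)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (1) implies (2). Suppose that $\Gamma$ contains a cycle. After blowing up
the points corresponding to its edges, the cycle has even length. Since $\Xx$ is
projective, the finitely many crossing points of the cycle lie in an affine open
subset $\Spec S$, and the cycle is a polygon in $S$. As $\zeta\in F$, Theorem
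\ref{realization} gives an obstructed quadruple. Thus (2) implies (3).

Assume (3). Let $\chi=(\chi_1,\dots,\chi_n)$ have vanishing consecutive cup
products, and represent $\chi_i$ by $f_i\in F^\times$. We construct a homomorphism
$G_F\to\UT_{n+1}$ with superdiagonal $\chi$. Fix a compatible system of $p$-power
roots of unity in $k$. A nonzero element $f$ of an extension of $k$ then has a
Kummer character $\theta_f$ with values in $\ZZ_p$.

After blowing up, there is a strict normal crossings divisor $D$ containing $Y$ and
the divisors of the $f_i$. For each component $Y_v$ of $Y$, choose $t_v\in F$ of
valuation one along $Y_v$, and a point $P_v\in Y_v$ at which $D$ is regular. Choose
$\Pp$ containing the singular points of $D$ and the points $P_v$, and large enough
that $t_v$ is a local equation for $Y_v$ at every point of $Y_v\setminus\Pp$.

\smallskip
\textit{Step 1: the points.}
For $P\in\Pp$, choose regular parameters $s_1,s_2$ of $\widehat R_P$ such that each
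component of $D$ through $P$ is defined by one of them. The units of $\widehat R_P$
are $p$-th powers. So over $F_P$ we have
\[\chi=\theta_{s_1}x+\theta_{s_2}y\quad\text{with }x,y\in\FF_p^n.\]
Since $-1$ is a $p$-th power, we have $(s_j,s_j)=0$, and therefore
\[0=\chi_i\cup\chi_{i+1}=(x_iy_{i+1}-x_{i+1}y_i)\,(s_1,s_2).\]
The symbol $(s_1,s_2)$ has a nonzero residue. So $u(x)$ and $u(y)$ commute by
(\ref{commute}). If $P$ is not one of the points $P_v$, we define
\[\rho_P:=u(x)^{\theta_{s_1}}\,u(y)^{\theta_{s_2}}:G_{F_P}\lra\UT_{n+1}.\]
This is a homomorphism with superdiagonal $\chi$.

\smallskip
\textit{Step 2: the components.}
Let $U=Y_v\setminus\Pp$, and let $\Pi$ be the maximal pro-$p$ quotient of the
fundamental group of $U$. \'Etale covers of $U$ lift uniquely to $\widehat R_U$, so
there is a natural map $G_{F_U}\to\Pi$. Write $f_i=t_v^{\varepsilon_i}g_i$ with
$g_i\in R_U^\times$, and let $\varepsilon\in\FF_p^n$ be the reduction of
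$(\varepsilon_i)$. Over $F_U$ we get
\[\chi=\theta_{t_v}\varepsilon+\ov\chi,\]
where $\ov\chi:\Pi\to\FF_p^n$ is given by the restrictions of the $g_i$ to $U$. The
vanishing of the residue of $\chi_i\cup\chi_{i+1}$ along $Y_v$ means that
$\varepsilon_i\ov\chi_{i+1}=\varepsilon_{i+1}\ov\chi_i$. By (\ref{commute}), the
matrix $u(\ov\chi(g))$ lies in the centralizer $C$ of $u(\varepsilon)$, for every
$g\in\Pi$.

Let $P\in\Pp\cap Y_v$ with $P\neq P_v$, and let $\wp$ be the branch of $Y_v$ at $P$.
Number the parameters so that $\wp=(s_1)$. Then $x=\varepsilon$, and $t_v=s_1h$ with
$h$ a unit at $\wp$. On $G_{F_\wp}$ consider the homomorphism
\[\psi_P:=u(\varepsilon)^{-\theta_{t_v}}\rho_P
=u(\varepsilon)^{-\theta_h}\,u(y)^{\theta_{s_2}}.\]
It takes values in $C$ and has superdiagonal $\ov\chi$. It is unramified, since $h$
and $s_2$ are units at $\wp$. The residue field of $F_\wp$ is a field of Laurent
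series over $k$, whose maximal pro-$p$ Galois group is $\ZZ_p$. So $\psi_P$ factors
through this group $\ZZ_p$, and so does the map $G_{F_\wp}\to\Pi$. Let
$\gamma_P\in\Pi$ and $c_P\in C$ be the images of a fixed generator.

The curve $U$ is affine, so $H^2(U,\FF_p)=0$ and $\Pi$ is a free pro-$p$ group. The
residues of the classes in $H^1(U,\FF_p)$ at the points of $\Pp\cap Y_v$ are subject
only to the condition that their sum is zero. Hence the elements $\gamma_P$ with
$P\neq P_v$ are independent in the Frattini quotient, and extend to a basis of
$\Pi$. Define $\psi:\Pi\to C$ by $\psi(\gamma_P)=c_P$, and by
$\psi(g)=u(\ov\chi(g))$ on the remaining basis elements. Its superdiagonal is
$\ov\chi$. Then
\[\rho_U:=u(\varepsilon)^{\theta_{t_v}}\,\psi:G_{F_U}\lra\UT_{n+1}\]
is a homomorphism with superdiagonal $\chi$. It agrees with $\rho_P$ on $G_{F_\wp}$
for every $P\in\Pp\cap Y_v$ other than $P_v$.

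\smallskip
\textit{Step 3: gluing.}
At $P=P_v$ there is a single branch $\wp$. The pair $(\theta_{s_1},\theta_{s_2})$
identifies the maximal pro-$p$ quotient of $G_{F_\wp}$ with $\ZZ_p^2$, and both
characters are defined on $G_{F_P}$. So the restriction of $\rho_U$ to $G_{F_\wp}$
extends to a homomorphism $\rho_P$ on $G_{F_P}$ which factors through $\ZZ_p^2$. Its
superdiagonal is $\chi$, since $\chi$ also factors through $\ZZ_p^2$ and the two
agree on $G_{F_\wp}$.

By Theorem \ref{patching}, there is $\rho:G_F\to\UT_{n+1}$ whose restrictions are
conjugate to the $\rho_P$ and the $\rho_U$. Conjugation in $\UT_{n+1}$ does not
change the superdiagonal. So the superdiagonal of $\rho$ agrees with $\chi$ over all
the fields $F_P$ and $F_U$. Since $\Gamma$ is a tree, it is equal to $\chi$.
\end{proof}

\begin{example}
The field $\CC((t))(x)$ satisfies strong Massey vanishing at every prime, as does
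the function field of any curve over $\CC((t))$ with good reduction. In particular,
the hypothesis on valuations in Theorem \ref{mainfunction}(2) cannot be omitted. The
dual graph of a Tate curve is homotopy equivalent to a circle, so its function field
carries an obstructed quadruple at every prime.
\end{example}

\begin{thebibliography}{99}

\bibitem{BCQ}
S.~Blumer, A.~Cassella, and C.~Quadrelli, \emph{Groups of $p$-absolute Galois type
that are not absolute Galois groups}, J. Pure Appl. Algebra \textbf{227} (2023),
107262.

\bibitem{ChCi}
D.~Chataur and J.~Cirici, \emph{Sheaves of $E$-infinity algebras and applications to
algebraic varieties and singular spaces}, Trans. Amer. Math. Soc. \textbf{375}
(2022), 925--960.

\bibitem{CPS}
J.-L. Colliot-Th\'el\`ene, R.~Parimala, and V.~Suresh, \emph{Lois de
r\'eciprocit\'e sup\'erieures et points rationnels}, Trans. Amer. Math. Soc.
\textbf{368} (2016), 4219--4255.

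\bibitem{Dw}
W.~G. Dwyer, \emph{Homology, Massey products and maps between groups}, J. Pure Appl.
Algebra \textbf{6} (1975), 177--190.

\bibitem{EM}
I.~Efrat and E.~Matzri, \emph{Triple Massey products and absolute Galois groups},
J. Eur. Math. Soc. \textbf{19} (2017), 3629--3640.

\bibitem{Fu}
W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{GS}
P.~Gille and T.~Szamuely, \emph{Central simple algebras and Galois cohomology},
Cambridge University Press, 2006.

\bibitem{GMT}
P.~Guillot, J.~Min\'a\v{c}, and A.~Topaz, \emph{Four-fold Massey products in Galois
cohomology}, with an appendix by O.~Wittenberg, Compos. Math. \textbf{154} (2018),
1921--1959.

\bibitem{HHK}
D.~Harbater, J.~Hartmann, and D.~Krashen, \emph{Local-global principles for torsors
over arithmetic curves}, Amer. J. Math. \textbf{137} (2015), 1559--1612.

\bibitem{HoWi}
M.~J. Hopkins and K.~G. Wickelgren, \emph{Splitting varieties for triple Massey
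products}, J. Pure Appl. Algebra \textbf{219} (2015), 1304--1319.

\bibitem{Liu}
Q.~Liu, \emph{Algebraic geometry and arithmetic curves}, Oxford University Press,
2002.

\bibitem{MMRT}
C.~Maire, J.~Min\'a\v{c}, R.~Ramakrishna, and N.~D. T\^an, \emph{On the strong
Massey vanishing property for number fields}, Math. Ann. \textbf{395} (2026),
Article 102.

\bibitem{MS1}
A.~Merkurjev and F.~Scavia, \emph{Degenerate fourfold Massey products over arbitrary
fields}, preprint, 2022.

\bibitem{MS2}
A.~Merkurjev and F.~Scavia, \emph{Non-formality of Galois cohomology modulo all
primes}, arXiv:2309.17004.

\bibitem{MT1}
J.~Min\'a\v{c} and N.~D. T\^an, \emph{Triple Massey products vanish over all
fields}, J. London Math. Soc. \textbf{94} (2016), 909--932.

\bibitem{MT2}
J.~Min\'a\v{c} and N.~D. T\^an, \emph{Counting Galois
$\mathbb{U}_4(\FF_p)$-extensions using Massey products}, J. Number Theory
\textbf{176} (2017), 76--112.

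\bibitem{PQ1}
A.~P\'al and G.~Quick, \emph{$A_3$-formality for pro-2 Demushkin groups},
arXiv:2607.01028.

\bibitem{PQ2}
A.~P\'al and G.~Quick, \emph{Weak and genuine $A_n$-formality for number fields},
arXiv:2610.11390.

\bibitem{PS}
A.~P\'al and E.~Szab\'o, \emph{The strong Massey vanishing conjecture for fields
with virtual cohomological dimension at most 1}, arXiv:1811.06192.

\bibitem{Po}
L.~Positselski, \emph{Koszulity of cohomology $=$ $K(\pi,1)$-ness $+$
quasi-formality}, J. Algebra \textbf{483} (2017), 188--229.

\end{thebibliography}

\end{document}
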